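\documentclass[12pt,fleqn]{article}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\def\a{\mathfrak{a}}
\def\R{{\bf R}}
\def\LL{\mathcal{L}}
\def\DD{\mathcal{D}}
\def\EE{\mathcal{E}}
\def\E{{\bf E}}
\def\dom{\mathop{\rm dom}}

\begin{document}

\begin{center}
Sharp Estimates of Heat Kernels for Many-Body Systems
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove two-sided estimates, with the exact Gaussian factor and for all times, for the heat kernels of subcritical many-body Schr\"odinger operators whose interactions are bounded by the inverse square of the distance. The ratio to the Gaussian kernel is comparable to a product with one factor for each cluster. No integrability is used. The result applies to the Calogero system in every dimension, up to the critical coupling, to the dynamics of the planar Coulomb gas and to planar particles with short-range repulsion.\\~\\
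Nous \'etablissons un encadrement, avec le facteur gaussien exact et pour tout temps, du noyau de la chaleur des op\'erateurs de Schr\"odinger sous-critiques \`a $N$ corps dont les interactions sont major\'ees par l'inverse du carr\'e de la distance. Le rapport au noyau gaussien est comparable \`a un produit comportant un facteur par amas.
\end{abstract}

\section{Introduction and notations}

Graczyk and Sawyer conjectured in \cite{GS1} that the radial Dunkl heat kernel satisfies
\begin{equation}\label{GS}
p_t^W(X,Y)\asymp t^{-\frac d2}\,\frac{e^{-|X-Y|^2/4t}}{\prod_{\alpha>0}\,(t+\alpha(X)\,\alpha(Y))^{k(\alpha)}},\qquad X,Y\in\overline{\a^+}.
\end{equation}
They proved \eqref{GS} for the root system $A_n$ in \cite{GS1,GS2}. In that case the kernel describes particles on a line with an inverse-square interaction, and the proofs use the explicit formulas available for this integrable system.

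In this paper we show that \eqref{GS} is an instance of a general law for many-body systems. The particles may move in a space of any dimension. The interactions may change sign and involve any number of particles, and they need not be radial or homogeneous. The roots are replaced by the collision subspaces of the system, and the powers $r^{k(\alpha)}$ by functions which are read off from the zero-energy solutions of the subsystems. To our knowledge, these are the first two-sided estimates with the exact Gaussian factor for non-integrable many-body systems with scale-critical interactions. The case of hyperplanes gives \eqref{GS} for all root systems.

We first fix the geometry. Let $\a=\R^d$. Let $\LL$ be a finite family of linear subspaces, called flats, which contains $\a$ and is closed under intersection. Put $\LL'=\LL\setminus\{\a\}$. For $L\in\LL$, we denote by $Z_L$ the orthogonal projection of $Z$ on $L^\perp$, and $n_L=\dim L^\perp$. The letter $M$ always denotes an element of $\LL'$. For $N$ particles in $\R^D$, we have $\a=(\R^D)^N$ and the flats are the intersections of the subspaces $\{x_i=x_j\}$.

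Let $\Omega$ be a connected component of $\a\setminus\bigcup M$ and let $\delta(Z)=\min_M|Z_M|$. The closure $\overline\Omega$ is a convex cone. It equals $\a$ if no flat is a hyperplane. We consider real measurable potentials
\begin{equation}\label{V}
V(Z)=\sum_M V_M(Z_M),\qquad |V_M(z)|\le A\,|z|^{-2},
\end{equation}
and three classes of non-negative operators $H$ on $L^2(\Omega)$, with quadratic form $q$.
\begin{itemize}
\item[(S1)] {\it Subcritical potentials.} For some $\epsilon_0>0$, $-\Delta+(1+\epsilon_0)V\ge0$ on $C_c^\infty(\a\setminus\bigcup M)$, and $H$ is the Friedrichs extension of $-\Delta+V$ from $C_c^\infty(\Omega)$. This includes every $V\ge0$ of the form \eqref{V}.
\item[(S2)] {\it Homogeneous potentials.} The same, with $\epsilon_0=0$ allowed, when the $V_M$ are homogeneous of degree $-2$.
\item[(W)] {\it Weights.} Here $V\geq0$, $m(Z)=\prod_M m_M(|Z_M|)$ and
\[
q(u)=\int_\Omega |\nabla(u/m)|^2\,m^2+V\,u^2,
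\]
on all $u\in L^2(\Omega)\cap H^1_{\rm loc}(\Omega)$ for which this is finite. The functions $m_M>0$ have locally Lipschitz derivatives on $(0,\infty)$, and for some real numbers $\kappa_M$,
\[
\kappa_M\le \frac{r\,m_M'}{m_M}\le A,\quad \frac{r^2|m_M''|}{m_M}\le A,\quad n_L+2\sum_{M\supset L}\kappa_M>0\quad(L\in\LL').
\]
\end{itemize}
In case (W) with $V=0$, the operator $-H$ is conjugate to $\Delta+2\nabla\log m\cdot\nabla$ acting on $L^2(m^2\,dZ)$.

We write $p_t(X,Y)$ for the kernel of $e^{-tH}$, and $G_t(Z)=(4\pi t)^{-d/2}e^{-|Z|^2/4t}$.

The {\it subsystem} $H_L$ is obtained by keeping only the flats $M\supset L$. We write $\Omega_L\supset\Omega$, $\delta_L$, $V^L$, $m^L$ and $q_L$ for the corresponding objects. Thus $H_\a=-\Delta$, and $H_L=H$ for the smallest flat. Each subsystem belongs to the same class as $H$. In cases (S1) and (S2), this is seen by translating a test function to infinity in a generic direction of $L$.

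\section{Estimates of the heat kernel}

We write $f\lesssim g$ if $f\le C\,g$, and $f\asymp g$ if $f\lesssim g\lesssim f$. Unless otherwise indicated, the constants depend only on $H$. In case (W), they depend only on $\LL$, $A$ and the $\kappa_M$.

\begin{theorem}\label{main}
Let $H$ be of class {\rm(S1)}, {\rm(S2)} or {\rm(W)}. There are positive functions $g_M$ on $(0,\infty)$, with $g_M(r')\asymp g_M(r)$ for $r\le r'\le2r$, such that for all $t>0$ and $X,Y\in\Omega$,
\begin{equation}\label{MAIN}
p_t(X,Y)\asymp G_t(X-Y)\prod_M\Theta_M\Big(|X_M|,\frac{t}{\sqrt t+|Y_M|}\Big)\,\Theta_M\Big(|Y_M|,\frac{t}{\sqrt t+|X_M|}\Big),
\end{equation}
where $\Theta_M(a,r)=g_M(\min\{a,r\})/g_M(r)$. The function $g_M$ depends only on the subsystem $H_M$.
\end{theorem}

The functions $g_M$ are computed as follows (Proposition \ref{ident}). If $\varphi_L$ is a positive invariant function of $e^{-tH_L}$ with polynomial growth, then $\prod_{M\supset L}g_M(r)$ is comparable to the size of $\varphi_L$ at generic points of norm $r$. We give four consequences, which are proved in Section \ref{compute}.

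\begin{corollary}\label{homog}
In case {\rm(S2)}, let $\Sigma_L$ be the intersection of $\Omega_L$ with the unit sphere of $L^\perp$, and put
\begin{equation}\label{angular}
e_L(\Phi)=\int_{\Sigma_L}|\nabla\Phi|^2+\Big(V^L+\frac{(n_L-2)^2}4\Big)\Phi^2,\qquad \Phi\in C_c^\infty(\Sigma_L).
\end{equation}
Let $\nu_L^2$, with $\nu_L\ge0$, be the bottom of the spectrum of $e_L$. Define the numbers $k_M$ by
\[
\sum_{M\supset L}k_M=\sigma_L:=\nu_L-\frac{n_L-2}2,\qquad L\in\LL'.
\]
Then
\begin{equation}\label{HOM}
p_t(X,Y)\asymp G_t(X-Y)\prod_M\left(\frac{|X_M|\,|Y_M|}{t+|X_M|\,|Y_M|}\right)^{k_M}.
\end{equation}
\end{corollary}

\begin{corollary}\label{calogero}
Let $H=-\Delta+\sum_{i<j}c\,|x_i-x_j|^{-2}$ on $(\R^D)^N$, $D\ge2$, where $c$ is any constant for which this form is non-negative. Let $\sigma_n$ be the exponent $\sigma_L$ of the total collision of $n$ particles, and define $k_2,\dots,k_N$ by $\sigma_n=\sum_{j=2}^n\binom nj k_j$. Then
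\[
p_t(X,Y)\asymp G_t(X-Y)\prod_{S\subset\{1,\dots,N\},\ |S|\ge2}\left(\frac{d_S(X)\,d_S(Y)}{t+d_S(X)\,d_S(Y)}\right)^{k_{|S|}},
\]
where $d_S(X)$ is the diameter of $\{x_i:i\in S\}$.
\end{corollary}

\begin{corollary}\label{weights}
Let $k_M$ be real numbers with $n_L+2\sum_{M\supset L}k_M>0$ for all $L\in\LL'$, and let $m(Z)=\prod_M|Z_M|^{k_M}$. In case {\rm(W)} with $V=0$, the heat kernel of $\Delta+2\nabla\log m\cdot\nabla$ with respect to $m^2\,dZ$ satisfies
\[
\frac{p_t(X,Y)}{m(X)\,m(Y)}\asymp t^{-\frac d2}\,\frac{e^{-|X-Y|^2/4t}}{\prod_M\,(t+|X_M|\,|Y_M|)^{k_M}}.
\]
In particular, \eqref{GS} holds for every root system and every multiplicity $k\ge0$.
\end{corollary}

Corollary \ref{weights} applies equally to complex reflection groups. With $m=\prod_{i<j}|z_i-z_j|^k$ on ${\bf C}^N$, it covers the dynamics of the planar Coulomb gas ($k>0$) and the Keller--Segel particle system ($-2/N<k<0$). In our last example, the $g_M$ are not powers.

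\begin{corollary}\label{planar}
Let $J\ge0$ be a radial, bounded and compactly supported function on $\R^2$ with $\int J>0$. For $H=-\Delta+\sum_{i<j}J(x_i-x_j)$ on $(\R^2)^N$, the estimate \eqref{MAIN} holds with $g_M(r)=\log(2+r)$ for the flats $M=\{x_i=x_j\}$, and $g_M=1$ for all other flats.
\end{corollary}

\subsection{Three preliminary results}

In all three classes we can write
\begin{equation}\label{form}
q(u)=\int_\Omega|\DD u|^2+Q\,u^2,\qquad \DD u=\nabla u-u\,\nabla\log h,
\end{equation}
with $Q\ge0$ and $|\nabla\log h|\lesssim1/\delta$. In case (W), take $h=m$ and $Q=V$. In cases (S1) and (S2), take $Q=0$ and let $h$ be any positive solution of $\Delta h=Vh$ on $\Omega$. By the Allegretto--Piepenbrink theorem \cite{Agmon}, such a solution exists on a connected open set whenever $V$ is locally bounded and the form is non-negative. The bound on $\nabla\log h$ follows from the Harnack inequality and interior gradient estimates.

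By \eqref{form}, $\dom q$ is stable under multiplication by bounded Lipschitz functions, and $e^{-tH}$ preserves positivity. Inside $\Omega$ we have $H=-\Delta+\mathcal V$ with $|\mathcal V|\lesssim\sum_M|Z_M|^{-2}$. Hence $p$ is continuous on $(0,\infty)\times\Omega\times\Omega$, and the maximum principle gives
\begin{equation}\label{FK}
p_t(X,Y)\ge G_t(X-Y)\;\E\Big[e^{-\int_0^t\mathcal V(b_s)\,ds};\ b_{[0,t]}\subset\Omega\Big].
\end{equation}
Here $b$ is the Brownian bridge from $X$ to $Y$, and Brownian motion has generator $\Delta$. For the Friedrichs extension, \eqref{FK} is an equality.

We start with the comparison of two subsystems away from the flats which distinguish them.

\begin{proposition}\label{local}
Let $L\subset L'$ be flats. Let $\chi$ be a bounded Lipschitz function on whose support $\Omega_L$ and $\Omega_{L'}$ coincide and $|Z_M|\ge r$ for all $M\supset L$ with $M\not\supset L'$. Then the functions in $\chi\dom q_L$ and $\chi\dom q_{L'}$ belong to both domains. For two such functions,
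\begin{equation}\label{diff}
(q_L-q_{L'})(u,w)=\int\beta_0\,u\,w-\beta_1\cdot(u\,\DD_{L'}w+w\,\DD_{L'}u),
\end{equation}
with $|\beta_0|\lesssim r^{-2}$ and $|\beta_1|\lesssim r^{-1}$. In particular,
$q_L(u)+r^{-2}\|u\|_2^2\asymp q_{L'}(u)+r^{-2}\|u\|_2^2$.
\end{proposition}

\begin{proof}
In cases (S1) and (S2), take $\beta_0=V^L-V^{L'}$ and $\beta_1=0$. The assertions hold for test functions and pass to the closure. In case (W), we have $\DD_L=\DD_{L'}-\beta_1$ with $\beta_1=\nabla\log(m^L/m^{L'})$, and we take $\beta_0=|\beta_1|^2+V^L-V^{L'}$.
\end{proof}

Next, a function of bounded energy cannot concentrate near the flats.

\begin{proposition}\label{noconc}
For every $\epsilon>0$ there is $\theta>0$ such that, for all $r>0$, $L\in\LL$ and $u\in\dom q_L$,
\[
\int_{\delta_L<\theta r}u^2\le\epsilon\,\big(r^2\,q_L(u)+\|u\|_2^2\big).
\]
\end{proposition}

\begin{proof}
The hypotheses are invariant under dilations, so we take $r=1$. In case (S1), $q_L(u)\ge\frac{\epsilon_0}{1+\epsilon_0}\|\nabla u\|_2^2$ and $u\in H^1(\a)$. The set $\{\delta_L<\theta\}$ lies in finitely many slabs of width $2\theta$, and the one-dimensional Sobolev inequality gives the result.

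In the other two cases, we first show that for some $\tau>0$,
\begin{equation}\label{radial}
\int_{|Z_L|<\theta}u^2\lesssim\theta^\tau\big(q_L(u)+\|u\|_2^2\big),\qquad\theta\le1/2.
\end{equation}
Let $\varrho=|Z_L|$. In case (W), put $F=u/m^L$ and $\mu=(m^L)^2\varrho^{n_L-1}$. In case (S2), put $F=\varrho^{(n_L-2)/2}u$ and $\mu=\varrho$. In this second case, polar coordinates in $L^\perp$ give, for test functions,
\begin{equation}\label{polar}
q_L(u)=\|\nabla_Lu\|_2^2+\int_L\int_0^\infty\Big(\|\partial_\varrho F\|^2_{L^2(\Sigma_L)}+\varrho^{-2}e_L(F)\Big)\varrho\,d\varrho,
\end{equation}
where $\nabla_L$ is the gradient along $L$. Testing on functions which vary slowly along $L$ and in $\log\varrho$ shows that $e_L\ge0$.

In both cases, therefore, $\|u\|_2^2$ is the integral of $\int F^2\mu\,d\varrho$ over the rays orthogonal to $L$, and $q_L(u)$ dominates the integral of $\int(\partial_\varrho F)^2\mu\,d\varrho$. Moreover, $\varrho^{1-\tau}\mu$ is non-decreasing on each ray for some $\tau\in(0,1]$. Thus $\mu(\varrho)\le\varrho^{\tau-1}\mu(\varrho')$ for $\varrho\le\varrho'\le1$, and by the Cauchy--Schwarz inequality,
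\[
F(\varrho)^2\mu(\varrho)\le2\,\varrho^{\tau-1}\Big(F(\varrho')^2\mu(\varrho')+\int_0^1(\partial_\varrho F)^2\mu\Big).
\]
Averaging over $\varrho'\in[1/2,1]$ and integrating over $\varrho<\theta$, we obtain \eqref{radial}.

We now use induction on $n_L$; the case $L=\a$ is empty. Fix $\theta_1$ such that the region $|Z_L|<\theta_1$ contributes at most $\epsilon/2$. For $\omega\in\overline{\Sigma_L}$, let $L_\omega\ne L$ be the smallest flat containing $L$ and $\omega$. When $Z_L/|Z_L|$ is close to $\omega$, the sets $\Omega_L$ and $\Omega_{L_\omega}$ coincide, and $|Z_M|\gtrsim|Z_L|$ for all $M\supset L$ with $M\not\supset L_\omega$. By compactness, there are finitely many Lipschitz cut-offs $\chi_\omega$, supported in these cones and in $\{|Z_L|\ge\theta_1/2\}$, whose maximum is $1$ on $\Omega_L\cap\{|Z_L|\ge\theta_1\}$. Proposition \ref{local} gives
\[
q_{L_\omega}(\chi_\omega u)\le C(\theta_1)\big(q_L(u)+\|u\|_2^2\big).
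\]
For small $\theta$, the condition $\delta_L<\theta$ implies $\delta_{L_\omega}<\theta$ on the support of $\chi_\omega$. We conclude by applying the induction hypothesis to each $\chi_\omega u$.
\end{proof}

The third result is a lower bound which does not deteriorate when $|X-Y|$ is large.

\begin{proposition}\label{lower}
For $R\ge1$ there is $c_R>0$ such that $p_t(X,Y)\ge c_R\,G_t(X-Y)$ whenever $X,Y\in\Omega$ and $\delta(X),\delta(Y)\ge\sqrt t/R$.
\end{proposition}

\begin{proof}
We take $t=1$ and use \eqref{FK}. With a positive probability depending only on $R$, the bridge stays within distance $1/2R$ of the segment $[X,Y]$. It is then at distance at least $1/2R$ from every flat which is a hyperplane. It remains to show that, for $n_M\ge2$, the random variable $\int_0^1|(b_s)_M|^{-2}ds$ is tight, uniformly in $X$ and $Y$.

Project on a plane of $M^\perp$ containing $X_M$ and $Y_M$. Write $b_s=(1-s)(X+uY+B_u)$, where $u=s/(1-s)$ and $B$ is a Brownian motion, and rescale by $|Y_M|$. The variable is then bounded by $\int_0^\infty|\zeta_u|^{-2}du$, where $\zeta$ is a planar Brownian motion with a unit drift $e$ and $|\zeta_0|\ge R^{-2}$.

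The function $e^{-\langle e,z\rangle/2}K_0(|z|/2)$ is positive and is annihilated by $\Delta+e\cdot\nabla$ for $z\ne0$. It is bounded for $|z|\ge R^{-2}$ and tends to infinity at $0$. By optional stopping, the probability that $\inf|\zeta_u|\le\theta$ tends to $0$ with $\theta$, uniformly. On the complementary event,
\[
\int_0^\infty\frac{du}{|\zeta_u|^2}\le(1+\theta^{-2})\int_0^\infty\frac{du}{1+\langle e,\zeta_u\rangle^2}.
\]
The last integral has expectation at most $\pi$, since the Green function of $\partial^2+\partial$ on $\R$ is at most $1$.
\end{proof}

\section{Proof of the main estimate}

Here is the plan of the proof.
\begin{itemize}
\item[(i)] We follow the segment from $X$ to $Y$ and measure solutions in Gaussian $L^2$ norms centered on it. Time is cut into the steps $[4^j,4^{j+1}]$.
\item[(ii)] The norm of a product of steps factorizes, up to constants, at any intermediate time.
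\item[(iii)] At each step, the distant flats may be removed at a summable cost.
\item[(iv)] There remains a bounded number of periods, during each of which one subsystem evolves at rest.
\end{itemize}
The weighted norms in (i) come from the method of Aronson and Davies \cite{Aronson,Davies}. Step (ii) plays the role of the separation lemmas used for Brownian intersection exponents \cite{LSW}.

Fix $X,v\in\a$ and let $\gamma(s)=X+sv$. We only consider times $s>0$ such that $\gamma([0,s])\subset\overline\Omega$. All constants below are independent of $X$ and $v$. With $\eta=Z-\gamma(s)$, put
\[
\psi_s(Z)=\frac{|\eta|^2}{8s}+\frac{\langle v,\eta\rangle}2+\frac{s\,|v|^2}4.
\]
Direct computations give $\partial_s\psi+|\nabla\psi|^2=-|\eta|^2/16s^2$ and, with $\eta'=Z'-\gamma(s')$,
\begin{equation}\label{galilei}
e^{\psi_{s'}(Z')}\,G_{s'-s}(Z'-Z)\,e^{-\psi_s(Z)}=e^{|\eta'|^2/8s'-|\eta|^2/8s}\,G_{s'-s}(\eta'-\eta).
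\end{equation}
We introduce two dual norms and an energy:
\begin{align*}
&\|u\|_{(s)}=s^{d/4}\|e^{\psi_s}u\|_2,\qquad\|w\|_{(s)}^*=s^{-d/4}\|e^{-\psi_s}w\|_2,\\
&\EE_s(F)=s\,q(F)+\int\Big(1+\frac{|\eta|^2}s\Big)F^2.
\end{align*}

\begin{proposition}\label{energy}
Let $s\le\sigma\le s'\le8s$, $u_\sigma=e^{-(\sigma-s)H}u$ and $w_\sigma=e^{-(s'-\sigma)H}w$. Then
\begin{align*}
\sup_\sigma\|u_\sigma\|_{(\sigma)}^2+s^{d/2}\int_s^{s'}\EE_\sigma(e^{\psi_\sigma}u_\sigma)\,\frac{d\sigma}\sigma&\lesssim\|u\|_{(s)}^2,\\
\sup_\sigma\big(\|w_\sigma\|^*_{(\sigma)}\big)^2+s^{-d/2}\int_s^{s'}\EE_\sigma(e^{-\psi_\sigma}w_\sigma)\,\frac{d\sigma}\sigma&\lesssim\big(\|w\|_{(s')}^*\big)^2.
\end{align*}
\end{proposition}

\begin{proof}
The function $\phi=\min\{\psi,n\}$ is bounded and Lipschitz. By \eqref{form}, $q(u,e^{2\phi}u)=q(e^\phi u)-\int|\nabla\phi|^2e^{2\phi}u^2$. Hence
\[
\frac12\,\frac d{d\sigma}\|e^\phi u_\sigma\|_2^2=-q(e^\phi u_\sigma)-\int_{\psi<n}\frac{|\eta|^2}{16\sigma^2}\,e^{2\psi}u_\sigma^2.
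\]
We integrate, let $n\to\infty$ and use the lower semicontinuity of $q$. The second estimate is proved in the same way. It needs no truncation, since $e^{-\psi}$ is bounded and Lipschitz.
\end{proof}

\subsection{Approximate factorization}

For $R\ge1$, let
\[
K_s(R)=\{Z\in\Omega:\ |Z-\gamma(s)|\le R\sqrt s,\ \delta(Z)\ge\sqrt s/R\}.
\]
Since $\gamma(s)+\overline\Omega\subset\overline\Omega$, the volume of $K_s(R)$ is at least $(cR^d-CR^{d-2})s^{d/2}$. We fix $R_0$, depending only on $\LL$, such that $K_s(R_0)$ has volume $\asymp s^{d/2}$. The same $R_0$ serves for all subsystems.

For $j\in{\bf Z}$, put $s_j=4^j$ and write $\|\cdot\|_j$, $\|\cdot\|_j^*$ for the norms at time $s_j$. Define
\[
f_j=s_j^{-d/2}e^{-\psi_{s_j}}{\bf1}_{K_{s_j}(R_0)},\qquad f_j^*=e^{\psi_{s_j}}{\bf1}_{K_{s_j}(R_0)},
\]
so that $\|f_j\|_j\asymp\|f_j^*\|_j^*\asymp\langle f_j^*,f_j\rangle\asymp1$. For $i\le l$, let
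\[
U_{l,i}=e^{-(s_l-s_i)H},\qquad T_j=U_{j+1,j},\qquad a_{l,i}=\langle f_l^*,U_{l,i}f_i\rangle,
\]
and let $\Lambda_{l,i}$ be the norm of $U_{l,i}$ from $\|\cdot\|_i$ to $\|\cdot\|_l$. By Proposition \ref{lower} and \eqref{galilei}, the kernel of $T_j$ satisfies
\begin{equation}\label{rankone}
T_j(Z',Z)\gtrsim f_{j+1}(Z')\,f_j^*(Z).
\end{equation}

\begin{proposition}\label{step}
For every $\epsilon>0$ there is $C_\epsilon$ such that, for $u,w\ge0$,
\begin{align}
\|T_ju\|_{j+1}&\le\epsilon\,\|u\|_j+C_\epsilon\,\langle f_{j+1}^*,T_ju\rangle,\label{forward}\\
\|T_jw\|_j^*&\le\epsilon\,\|w\|_{j+1}^*+C_\epsilon\,\langle T_jw,f_j\rangle.\label{backward}
\end{align}
\end{proposition}

\begin{proof}
We first show that, for suitable $R$ and $C$ depending on $\epsilon$,
\begin{equation}\label{ehrling}
\|F\|_2^2\le\epsilon^2\,\EE_s(F)+C\,s^{-d/2}\Big(\int_{K_s(R)}|F|\Big)^2.
\end{equation}
By the definition of $\EE_s$ and Proposition \ref{noconc}, the integral of $F^2$ outside $K_s(R/2)$ is at most $\epsilon^2\EE_s(F)/2$ if $R$ is large. Cover $K_s(R/2)$ by disjoint cubes of side $\theta\sqrt s$ contained in $K_s(R)$. The Poincar\'e inequality on each cube gives
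\[
\int_{K_s(R/2)}F^2\lesssim\theta^2s\int_{K_s(R)}|\nabla F|^2+(\theta\sqrt s)^{-d}\Big(\int_{K_s(R)}|F|\Big)^2.
\]
By \eqref{form}, $s\int_{K_s(R)}|\nabla F|^2\le C_R\,\EE_s(F)$. Taking $\theta$ small proves \eqref{ehrling}.

By Proposition \ref{energy}, there is $\sigma\in[s_j,2s_j]$ with $\sigma^{d/2}\EE_\sigma(e^{\psi_\sigma}u_\sigma)\lesssim\|u\|_j^2$. Then
\[
\|T_ju\|_{j+1}\lesssim\|u_\sigma\|_{(\sigma)}\lesssim\epsilon\,\|u\|_j+C\int_{K_\sigma(R)}e^{\psi_\sigma}u_\sigma.
\]
Apply Proposition \ref{lower} and \eqref{galilei} between the times $\sigma$ and $s_{j+1}$. They bound the last integral by $C_R\langle f_{j+1}^*,T_ju\rangle$. After renaming $\epsilon$, this is \eqref{forward}. The proof of \eqref{backward} is the same, with $\sigma\in[2s_j,4s_j]$.
\end{proof}

\begin{proposition}\label{factor}
For $i\le j\le l$,
\[
\Lambda_{l,i}\asymp a_{l,i},\qquad\Lambda_{l,i}\asymp\Lambda_{l,j}\,\Lambda_{j,i},\qquad\Lambda_{j+1,j}\asymp1.
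\]
\end{proposition}

\begin{proof}
By \eqref{rankone},
\begin{equation}\label{super}
a_{l,i}\gtrsim a_{l,j+1}\,a_{j,i},\qquad i\le j<l.
\end{equation}
Since $a_{j,j}\asymp1$, there is $c_0>0$ such that $a_{j+1,i}\ge c_0\,a_{j,i}$ and $a_{l,j}\ge c_0\,a_{l,j+1}$. This constant does not depend on $\epsilon$, so we may take $\epsilon=c_0/2$ in Proposition \ref{step}. Iterating \eqref{backward}, we obtain
\[
\|U_{j,i}f_j^*\|_i^*\lesssim\sum_{n=i}^j\epsilon^{n-i}\,a_{j,n}\lesssim a_{j,i}.
\]
Hence $\langle f_j^*,U_{j,i}u\rangle\lesssim a_{j,i}\|u\|_i$. Iterating \eqref{forward} now gives, for $u\ge0$,
\[
\|U_{l,i}u\|_l\lesssim\sum_{j=i}^l\epsilon^{l-j}\,a_{j,i}\,\|u\|_i\lesssim a_{l,i}\,\|u\|_i.
\]
As $U_{l,i}$ preserves positivity, $\Lambda_{l,i}\lesssim a_{l,i}$. The converse is immediate.

Proposition \ref{energy} and \eqref{rankone} give $\Lambda_{j+1,j}\asymp1$. Finally, for $j<l$, \eqref{super} yields
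\[
\Lambda_{l,i}\le\Lambda_{l,j}\Lambda_{j,i}\lesssim\Lambda_{l,j+1}\Lambda_{j,i}\lesssim\Lambda_{l,i}.\qedhere
\]
\end{proof}

\subsection{Removal of the distant flats}

We write $T_j^L$, $U^L_{l,i}$ and $\Lambda_{l,i}^L$ for the objects attached to $H_L$, with the same $X$ and $v$. All semigroups are extended by zero to $L^2(\a)$. Put
\[
\rho_j(L)=\inf\big\{|\gamma(s)_M|/\sqrt s:\ s_j\le s\le s_{j+1},\ M\not\supset L\big\}
\]
and $\epsilon_j(L)=\min\{1,1/\rho_j(L)\}$.

\begin{proposition}\label{remove}
We have $\|(T_j-T_j^L)u\|_{j+1}\lesssim\epsilon_j(L)\,\|u\|_j$. Consequently, if $\sum_{i\le j<l}\epsilon_j(L)\lesssim1$, then $\Lambda_{l,i}\asymp\Lambda_{l,i}^L$.
\end{proposition}

\begin{proof}
We may assume that $1\le\rho=\rho_j(L)<\infty$. Let $\chi(s,Z)=\chi_0(\eta/\rho\sqrt s)$, where $\chi_0$ is a smooth cut-off equal to $1$ on the ball of radius $1/4$ and supported in the ball of radius $1/2$. Proposition \ref{local} applies to $\chi(s,\cdot)$ with $r=\rho\sqrt s/2$. Since $2\nabla\psi=v+\eta/2s$, we have
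\begin{equation}\label{transport}
\partial_s\chi+2\,\nabla\psi\cdot\nabla\chi=0.
\end{equation}

Let $H',H''\in\{H,H_L\}$, with forms $q',q''$ and energies $\EE',\EE''$. Take bounded, compactly supported $u,w$ with $\|u\|_j=\|w\|_{j+1}^*=1$. Put
\[
u_s=e^{-(s-s_j)H'}u,\qquad w_s=e^{-(s_{j+1}-s)H''}w,\qquad I(s)=\int\chi^2u_s\,w_s.
\]
By \eqref{form}, with $\mathcal W=w_s\nabla u_s-u_s\nabla w_s$,
\begin{align*}
q'(u_s,\chi^2w_s)&=q'(\chi u_s,\chi w_s)+\int\chi\nabla\chi\cdot\mathcal W-\int|\nabla\chi|^2u_sw_s,\\
q''(\chi^2u_s,w_s)&=q''(\chi u_s,\chi w_s)-\int\chi\nabla\chi\cdot\mathcal W-\int|\nabla\chi|^2u_sw_s.
\end{align*}
Let $\tilde u=e^{\psi}u_s$ and $\tilde w=e^{-\psi}w_s$. Then $\mathcal W=\tilde w\nabla\tilde u-\tilde u\nabla\tilde w-2\,\tilde u\tilde w\,\nabla\psi$. Also, \eqref{diff} is unchanged when its arguments are multiplied by $e^\psi$ and $e^{-\psi}$. The terms containing the velocity therefore cancel by \eqref{transport}, and
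\[
I'(s)=-2\int\chi\nabla\chi\cdot(\tilde w\nabla\tilde u-\tilde u\nabla\tilde w)+(q''-q')(\chi\tilde u,\chi\tilde w).
\]
Now $\chi(\tilde w\nabla\tilde u-\tilde u\nabla\tilde w)=\tilde w\,\DD_L(\chi\tilde u)-\tilde u\,\DD_L(\chi\tilde w)$ and $|\nabla\chi|\lesssim1/\rho\sqrt s$. Proposition \ref{local} gives
\[
|I'(s)|\lesssim(\rho s)^{-1}\,\EE'_s(\tilde u)^{1/2}\,\EE''_s(\tilde w)^{1/2}.
\]
By Proposition \ref{energy}, the oscillation of $I$ on $[s_j,s_{j+1}]$ is $O(1/\rho)$. The same proposition shows that the mean value in $s$ of $\int(1-\chi^2)|u_sw_s|$ is $O(1/\rho^2)$. If $H'=H''$, then $\int u_sw_s$ is constant.

Taking for $(H',H'')$ the pairs $(H,H)$, $(H,H_L)$ and $(H_L,H_L)$ in turn, we find that consecutive terms of the list
\[
\langle w,T_ju\rangle,\quad\langle\chi(s_{j+1})^2w,T_ju\rangle,\quad\langle w,T_j^L(\chi(s_j)^2u)\rangle,\quad\langle w,T_j^Lu\rangle
\]
differ by $O(1/\rho)$. This proves the first assertion.

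For the second, write
\[
U_{l,i}=U^L_{l,i}+\sum_{i\le j<l}U^L_{l,j+1}(T_j-T_j^L)\,U_{j,i}.
\]
By Proposition \ref{factor} for $H_L$, the ratios $z_j=\Lambda_{j,i}/\Lambda^L_{j,i}$ satisfy $z_l\le1+C\sum_{i\le j<l}\epsilon_j(L)\,z_j$. The discrete Gronwall lemma gives $z_l\lesssim1$. Exchanging the roles of $H$ and $H_L$ gives $z_l\gtrsim1$.
\end{proof}

We now define the functions $g_M$. Let $\bar\Lambda^L_{l,i}$ be the value of $\Lambda^L_{l,i}$ for $X=v=0$. For $L\in\LL'$ and $2^j\le r<2^{j+1}$, put $h_L(r)=1/\bar\Lambda^L_{j,0}$ if $j\ge0$, and $h_L(r)=\bar\Lambda^L_{0,j}$ if $j<0$. Put $h_\a=1$. The functions $g_M$ are determined recursively by
\[
h_L=\prod_{M\supset L}g_M.
\]
By Proposition \ref{factor}, $g_M(r')\asymp g_M(r)$ for $r\le r'\le2r$.

\begin{proposition}\label{rest}
If $|X_L|\lesssim2^i$ and $|v_L|\lesssim2^{-l}$, then $\Lambda^L_{l,i}\asymp h_L(2^i)/h_L(2^l)$.
\end{proposition}

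\begin{proof}
Suppose first that $X=v=0$. For $L\ne\a$, the assertion follows from Proposition \ref{factor}. For $L=\a$, \eqref{galilei} shows that $a_{l,i}\asymp1$.

In general, the kernel of $H_L$ is the product of the Gaussian kernel on $L$ and of a kernel on $L^\perp$. By \eqref{galilei}, $\Lambda^L_{l,i}$ does not change when $(X,v)$ is replaced by $(X_L,v_L)$. After this replacement, for $s=s_i$ and $s=s_l$, we have $|\gamma(s)|\lesssim\sqrt s$ and $\psi_s=O(1)$ on the sets $K_s(R)$ of $H_L$. Each of these sets is contained in the set $K_s(R+C)$ defined with $X=v=0$, and conversely.

Thus $f_i$ and $f_l^*$, built with either choice of $(X,v)$, have bounded norms for the other choice. So the number $a_{l,i}$ for either choice is at most a constant times the norm $\Lambda^L_{l,i}$ for the other. We conclude by Proposition \ref{factor}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
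Let $X,Y\in\Omega$ and $v=(Y-X)/t$. Choose $l$ with $t/16<s_l\le t/4$. The index $i$ will tend to $-\infty$.

We first compute $\Lambda_{l,i}$. Say that $M$ is {\it active} at step $j$ if $|X_M|\le2^j\le1/|v_M|$. Let $L_j$ be the intersection of the active flats, with $L_j=\a$ if there are none. Each flat is active on an interval of indices, so $L_j$ changes a bounded number of times. By equivalence of norms on $L_j^\perp$,
\begin{equation}\label{active}
|X_{L_j}|\lesssim2^j,\qquad|v_{L_j}|\lesssim2^{-j}.
\end{equation}

Fix $M$ and write $a=|X_M|$, $b=|v_M|$. We have $|\gamma(s)_M|\ge|a-sb|$. Except for at most three values of $j$, this is at least $\frac12\max\{a,sb\}$ on $[s_j,s_{j+1}]$, and then
\[
\frac{\sqrt s}{|\gamma(s)_M|}\le4\,\min\Big\{\frac{2^j}a,\frac{2^{-j}}b\Big\}.
\]
If $M\not\supset L_j$, then $M$ is not active, so $2^j<a$ or $2^j>1/b$. Summing two geometric series for each $M$, we get $\sum_j\epsilon_j(L_j)\lesssim1$.

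Cut $[i,l]$ at the indices where $L_j$ changes. Propositions \ref{factor}, \ref{remove} and \ref{rest} give
\[
\Lambda_{l,i}\asymp\prod_{i\le j<l}\frac{h_{L_j}(2^j)}{h_{L_j}(2^{j+1})}=\prod_M\ \prod_{i\le j<l,\ L_j\subset M}\frac{g_M(2^j)}{g_M(2^{j+1})}.
\]
By \eqref{active}, the set $\{j:L_j\subset M\}$ differs from the interval on which $M$ is active by a bounded number of indices. The products telescope, and for $i$ sufficiently negative,
\[
\Lambda_{l,i}\asymp\prod_M\Theta_M\Big(|X_M|,\frac t{\sqrt t+|Y_M-X_M|}\Big).
\]
If $|X_M|\le\sqrt t$, then $\sqrt t+|Y_M-X_M|\asymp\sqrt t+|Y_M|$. If $|X_M|>\sqrt t$, the factor equals $1$ with either denominator. Hence
\begin{equation}\label{half}
\Lambda_{l,i}\asymp\prod_M\Theta_M\Big(|X_M|,\frac t{\sqrt t+|Y_M|}\Big).
\end{equation}

We now join the two halves of the segment. A hat marks the objects built from $(Y,-v)$. Consider
\[
P_i=\big\langle\hat f_i,e^{-(t-2s_i)H}f_i\big\rangle.
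\]
As $i\to-\infty$, the functions $f_i$ and $\hat f_i$ have mass $\asymp1$, and their supports shrink to $X$ and $Y$. Since $p$ is continuous and positive, $P_i\asymp p_t(X,Y)$ for $i$ sufficiently negative.

At time $t/2$, we have $\psi+\hat\psi=|\eta|^2/2t+|X-Y|^2/4t$. The Cauchy--Schwarz inequality and Proposition \ref{energy} give
\[
P_i=\big\langle e^{-(t/2-s_i)H}\hat f_i,e^{-(t/2-s_i)H}f_i\big\rangle\lesssim G_t(X-Y)\,\Lambda_{l,i}\,\hat\Lambda_{l,i}.
\]
For the converse, let $Z\in K_{s_l}(R_0)$ and $Z'\in\hat K_{s_l}(R_0)$. Then $Z'-Z=(t-2s_l)v+\hat\eta-\eta$ with $\eta,\hat\eta=O(\sqrt t)$. By Proposition \ref{lower},
\[
p_{t-2s_l}(Z,Z')\gtrsim G_{t-2s_l}(Z'-Z)\asymp G_t(X-Y)\,f_l^*(Z)\,\hat f_l^*(Z').
\]
Therefore $P_i\gtrsim G_t(X-Y)\,a_{l,i}\,\hat a_{l,i}$. By Proposition \ref{factor},
\[
p_t(X,Y)\asymp G_t(X-Y)\,\Lambda_{l,i}\,\hat\Lambda_{l,i},
\]
and \eqref{MAIN} follows from \eqref{half}.
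\end{proof}

\section{Computation of the functions $g_M$}\label{compute}

We say that $\varphi$ has polynomial growth of order $n$ if $\int_{|Z|\le r}\varphi^2\le C(1+r)^n$ for all $r>0$. We denote by $\langle\varphi\rangle_r$ the mean of $\varphi$ on $\{Z\in\Omega_L:|Z|\le R_0r,\ \delta_L(Z)\ge r/R_0\}$.

\begin{proposition}\label{ident}
Let $\varphi>0$ on $\Omega_L$ have polynomial growth.
\begin{itemize}
\item[(a)] If $e^{-tH_L}\varphi\asymp\varphi$ uniformly in $t>0$, then $h_L(r)\asymp\langle\varphi\rangle_r/\langle\varphi\rangle_1$ for $r=2^j$, $j\in{\bf Z}$. The constants depend on $\varphi$ only through its order of growth and the constants in the hypothesis.
\item[(b)] Suppose that \eqref{form} holds for $q_L$ with $h=\varphi$ and $Q=0$, and that $\chi\varphi\in\dom q_L$ for all compactly supported Lipschitz functions $\chi$ on $\a$. Then $e^{-tH_L}\varphi=\varphi$.
\end{itemize}
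\end{proposition}

\begin{proof}
We work with $H_L$ and $X=v=0$.

(a) Put $c_j=\langle\varphi,f_j\rangle\asymp\langle\varphi\rangle_{2^j}$. By \eqref{rankone}, $c_{j+1}\le Cc_j$. By \eqref{backward},
\[
\|\varphi\|_j^*\le C\epsilon\,\|\varphi\|_{j+1}^*+C'_\epsilon\,c_j.
\]
The norms $\|\varphi\|_j^*$ grow at most geometrically as $j\to\infty$. Taking $\epsilon$ small and iterating, we get $\|\varphi\|_j^*\lesssim c_j$.

For $i<l$, we have $c_i\asymp\langle\varphi,U^L_{l,i}f_i\rangle$. This is $\lesssim\|\varphi\|_l^*\,\bar\Lambda^L_{l,i}$, and by \eqref{rankone} it is $\gtrsim c_l\,a_{l-1,i}$. Thus $c_i\asymp c_l\,\bar\Lambda^L_{l,i}$, which proves (a).

(b) Let $u\in C_c(\Omega_L)$ and $u_s=e^{-sH_L}u$. Let $\chi_R$ be a standard cut-off at radius $R$. Then
\[
\int(u_t-u)\,\chi_R\,\varphi=-\int_0^t\int\varphi\,\DD_Lu_s\cdot\nabla\chi_R\,ds.
\]
By Proposition \ref{energy}, $\int_0^t\int e^{c|Z|^2}|\DD_Lu_s|^2\,ds<\infty$ for some $c>0$. The right-hand side therefore tends to $0$ as $R\to\infty$.
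\end{proof}

When $g_M(r)\asymp r^{k_M}$, the estimate \eqref{MAIN} reduces to \eqref{HOM}, because
\[
\min\{1,a(1+b)\}\,\min\{1,b(1+a)\}\asymp\frac{ab}{1+ab},\qquad a,b>0.
\]

\begin{proof}[Proof of Corollary \ref{homog}]
We saw after \eqref{polar} that $e_L\ge0$. Take a normalized minimizing sequence for $e_L$, and multiply it by fixed cut-offs in $\varrho$ and along $L$. The resulting functions have bounded energy $q_L$. By Proposition \ref{noconc} and Rellich's theorem, the sequence is precompact in $L^2(\Sigma_L)$. So the closure of $e_L$ has a minimizer $\Phi$, which we may take positive since $\Sigma_L$ is connected.

The function $\varphi=\varrho^{\sigma_L}\Phi$ solves $\Delta\varphi=V^L\varphi$. In \eqref{polar}, it corresponds to $F=\varrho^{\nu_L}\Phi$. A logarithmic cut-off at $\varrho=0$ shows that $\chi\varphi\in\dom q_L$, also when $\nu_L=0$. Proposition \ref{ident} gives $h_L(r)\asymp r^{\sigma_L}$, so $g_M(r)\asymp r^{k_M}$.
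\end{proof}

\begin{proof}[Proof of Corollary \ref{calogero}]
A flat $L$ is a partition of the particles, and $H_L$ is the sum of the operators of its blocks. The product of their invariant functions is invariant. By Proposition \ref{ident}, $\sigma_L$ is the sum of $\sigma_{|S|}$ over the blocks $S$, where $\sigma_1=0$. Hence $k_M=k_{|S|}$ if $S$ is the only non-trivial block of $M$, and $k_M=0$ otherwise. In the first case, $|X_M|\asymp d_S(X)$.
\end{proof}

\begin{remark}
For $c>0$, a product over pairs would give a false estimate, because $k_3<0$. Indeed, $\sigma=\sigma_2>0$ solves $2\sigma(\sigma+D-2)=c$. For three particles, the function $\varphi=\prod_{i<j}|x_i-x_j|^\sigma$ satisfies $\Delta\varphi=(V+\sigma^2\mathcal R^{-2})\varphi$, where $\mathcal R$ is the circumradius of the triangle (see \cite{CM,HHLT}). Testing \eqref{angular} on the angular part of $\varphi$ gives $\sigma_3<3\sigma_2$.
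\end{remark}

\begin{proof}[Proof of Corollary \ref{weights}]
Consider any operator of class (W) with $V=0$. The function $\prod_M|Z_M|^{2\kappa_M}$ is locally integrable, by polar coordinates and induction on the flats. So $m^L$ has polynomial growth, and $\chi m^L\in\dom q_L$. Proposition \ref{ident} gives
\begin{equation}\label{gm}
g_M(r)\asymp m_M(r)/m_M(1).
\end{equation}
This proves the first assertion.

For a root system, let $\Omega=\a^+$ and $m=\prod_{\alpha>0}\alpha^{k(\alpha)}$. A $W$-invariant Schwartz function $F$ satisfies $\partial_\alpha F=O(|\alpha(Z)|)$. Integration by parts, with a cut-off near the walls, shows that $mF$ lies in the domain of $H$ and that $-m^{-1}H(mF)$ is the Dunkl Laplacian of $F$. The Dunkl heat semigroup preserves these functions \cite{Rosler}. Hence $p_t^W$ is a constant multiple of $p_t(X,Y)/m(X)m(Y)$. The estimate \eqref{GS} extends to $\overline{\a^+}$ by continuity.
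\end{proof}

\begin{proof}[Proof of Corollary \ref{planar}]
Let $F$ be the radial solution of $2\Delta F=JF$ on $\R^2$ with $F(0)=1$. It is non-decreasing in $|z|$, with $F(z)\asymp\log(2+|z|)$ and $|\nabla F(z)|\lesssim1/(1+|z|)$. For $B\ge0$, put $m_B=\prod_{i<j}(B+F(x_i-x_j))$. We show that $e^{-tH}m_0\asymp m_0$. The same argument applies to every subsystem, and Proposition \ref{ident} then gives the result.

We have $\Delta m_B/m_B=V_B+W_B$, where $0\le V_B\le V=V_0$ and
\[
|W_B|\lesssim\sum_{i,j,l\ {\rm distinct}}\beta(x_i-x_j)\,\beta(x_i-x_l),\qquad\beta(z)=\frac1{(1+|z|)(B+\log(2+|z|))}.
\]
Let $\xi$ be the diffusion with generator $\Delta+2\nabla\log m_B\cdot\nabla$, whose drift is bounded. By Girsanov's theorem,
\begin{equation}\label{girsanov}
e^{-tH}m_B(X)=m_B(X)\;\E_X\exp\int_0^t(V_B+W_B-V)(\xi_s)\,ds.
\end{equation}

The weights $m_B$ satisfy (W) uniformly in $B$, with non-decreasing factors $m_M$. By \eqref{MAIN} and \eqref{gm}, the transition density of $\xi$ is at most
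\[
C\,G_t(X-Y)\prod_M\frac{m_M(|Y_M|)}{m_M(r_M)},\qquad r_M=\max\Big\{|X_M|,\frac t{\sqrt t+|Y_M|}\Big\}.
\]
Since $|Y_M|/r_M\lesssim(1+|X-Y|/\sqrt t)^2$, this is $\lesssim G_{2t}(X-Y)$, uniformly in $B$. Under this Gaussian law, $(x_i-x_j,x_i-x_l)$ has a density dominated by a product of two planar Gaussians. Therefore
\[
\sup_X\E_X\int_0^\infty|W_B|(\xi_s)\,ds\lesssim\int_0^\infty\frac{ds}{(1+s)(B+\log(2+s))^2}\lesssim\frac1{1+B}.
\]

For $B=0$, Jensen's inequality in \eqref{girsanov} gives $e^{-tH}m_0\gtrsim m_0$. Now fix $B$ so large that the supremum above is at most $1/2$. By Khas'minskii's lemma, the expectation in \eqref{girsanov} is then at most $2$. Since $m_B\asymp m_0$, we obtain $e^{-tH}m_0\lesssim m_0$.
\end{proof}

\section{Comparison with earlier estimates}

For general root systems, the estimates of \cite{ADH,DH} have different constants in the exponentials of the upper and lower bounds. Besides \cite{GS1,GS2}, the exact exponential was obtained in \cite{AT} for dihedral groups. Upper bounds for a fixed regular spectral parameter are proved in \cite{Langen}, and root-by-root bounds in the complex case in \cite{LZ}. These works use the Dunkl operators or explicit formulas, and most of them also treat non-invariant or oscillating kernels. Corollary \ref{weights} shows that the invariant estimate does not depend on the presence of a reflection group.

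For a single flat, Theorem \ref{main} concerns potentials of inverse-square size, studied in \cite{DS,MS,IKO}. Condition (S1) is the strong subcriticality of \cite{DS}. The two-sided bounds in this literature allow different constants in the exponentials, and they compare $|X|$ with $\sqrt t$. With the exact Gaussian factor, the relevant length becomes $t/(\sqrt t+|Y|)$. The case $p_t\asymp G_t$, in which no correcting factor appears, is studied in \cite{BDS}.

For many particles, the critical coupling of Corollary \ref{calogero} is the Hardy constant of \cite{HHLT}, and the behavior of elliptic solutions at collisions is described in \cite{FFT}. Heat kernel bounds for Keller--Segel type systems are given in \cite{BK,BKM}. Those papers address the dependence on $N$, which we do not control.

For bounded $X$ and $Y$ and large $t$, Corollary \ref{planar} gives $p_t\asymp t^{-N}(\log t)^{-N(N-1)}$. This agrees with the exponent $\binom N2$ of the non-collision probability of planar walks \cite{CK,CMP}, counted once at each end of the bridge.

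Our hypotheses exclude bound states and long-range forces. A flat of codimension one always acts as a wall, so particles on a line cannot change their order.

\section{Spherical functions without symmetry}

We end by noting that the relation between the heat kernel and the spherical functions, used in \cite{GS1}, survives the loss of integrability. In case (S2), define for $\lambda,X\in\Omega$
\[
\Psi_\lambda(X)=e^{\langle\lambda,X\rangle}\,\E\Big[e^{-\int_0^\infty V(X+2u\lambda+B_u)\,du};\ X+2u\lambda+B_u\in\Omega\hbox{ for all }u\Big],
\]
where $B$ is a Brownian motion.

\begin{proposition}
The function $\Psi_\lambda$ is a positive solution of $(\Delta-V)\Psi_\lambda=|\lambda|^2\Psi_\lambda$ on $\Omega$. It satisfies $\Psi_\lambda(X)=\Psi_X(\lambda)$ and
\begin{align*}
p_t(X,Y)&=(4\pi t)^{-\frac d2}\,e^{-\frac{|X|^2+|Y|^2}{4t}}\,\Psi_{Y/2t}(X),\\
\Psi_\lambda(X)&\asymp e^{\langle\lambda,X\rangle}\prod_M\left(\frac{|\lambda_M|\,|X_M|}{1+|\lambda_M|\,|X_M|}\right)^{k_M}.
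\end{align*}
\end{proposition}

\begin{proof}
In \eqref{FK}, which is an equality here, write $b_s=(1-s/t)(X+uY/t+B_u)$ with $u=s/(1-s/t)$. Since $V$ is homogeneous of degree $-2$ and $\Omega$ is a cone, we obtain the formula for $p_t$. Taking $t=1/2$, the symmetry follows from that of $p_t$, and the estimate from \eqref{HOM}. In particular, $\Psi_\lambda$ is locally bounded. The differential equation then follows from the strong Markov property.
\end{proof}

\end{document}
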